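\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title{Bishop--Gromov inequality on metric spaces via coarse Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Bishop--Gromov inequality for the maximal volume of balls under a lower bound on Ollivier's coarse Ricci curvature. It holds for every random walk on a Polish space that is non-degenerate at unit scale, and it needs no dimension condition, no reversibility and no graph structure. The main step is to show that non-negative curvature confines the heat kernel at time $t$ to a ball of radius of order $\sqrt t$. To our knowledge, both results are new even for unweighted graphs of bounded degree. In the same generality, we show that harmonic functions of a given polynomial growth form a finite-dimensional space, and we obtain versions of the theorems of Milnor and of Bonnet and Myers.
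\end{abstract}

\tableofcontents

\section{Introduction}

The inequality of Li and Yau \cite{LY} and the Bishop--Gromov inequality are the two basic tools on manifolds of non-negative Ricci curvature. The first one compares values of the heat kernel. The second one states, in dimension $n$,
\[
\mathrm{Ric}\ge0\ \Longrightarrow\ \vol B(x,R)\le (R/r)^n\vol B(x,r)\qquad(r\le R).
\]

On graphs, Li--Yau inequalities were obtained by Bauer, Horn, Lin, Lippner, Mangoubi and Yau \cite{BHL} and by M\"unch \cite{M1}. Both works assume non-linear curvature-dimension conditions, and \cite{M1} names more general state spaces as a further goal. Volume doubling was later derived from the linear condition with a finite dimension parameter \cite{M2}, and in 2026, for bounded degree, without one \cite{GHH}.

A notion of curvature which makes sense on any metric space was introduced by Ollivier \cite{O1}. A random walk $(m_x)$ has \emph{coarse Ricci curvature at least $-K$} if its steps satisfy
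\[
W(m_x,m_y)\le(1+K)\,d(x,y)
\]
in the transport distance $W$. Ollivier asked whether this yields a Bishop--Gromov theorem \cite[Problem L]{O2}.

The progress on this question concerns graphs of bounded degree with their combinatorial distance. Salez \cite{S} excluded expanders. Brena, Hutchcroft and M\"unch \cite{BHM} proved polynomial growth and doubling for transitive graphs. Zhou \cite{Z} proved subexponential growth and nearly diffusive displacement in general. Very recently, Bai, Cheng and Hua \cite{BCH1} and Ding, Liu and Zhou \cite{DLZ} showed
\[
\text{bounded degree and }K=0\ \Longrightarrow\ \#B(x,R)\le C(1+R)^N .
\]
According to \cite{DLZ}, polynomial growth for reversible chains has also been announced by Brena, Hutchcroft and M\"unch. Finite dimensionality for harmonic functions on unweighted graphs followed in \cite{BCH2}. A comparison of \emph{two} large radii, which is the point of the Bishop--Gromov inequality, was obtained by Bai and Cheng \cite{BC} for graphs with finitely many triangles.

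The counting argument of \cite{DLZ} uses that distances are integers. It cannot extend to Ollivier's setting, where a space of bounded geometry can have non-negative curvature and superpolynomial covering numbers (Example \ref{ex:surface}).

In this article, we work in Ollivier's setting. We only assume that the walk is \emph{$\alpha$-regular}: its steps have an exponential moment, nearby steps overlap, and a step approaches any given distant point with probability at least $\alpha$ (Definition \ref{def:reg}). This covers bounded-degree graphs with real edge lengths, ball walks on locally doubling length spaces, and Brownian motion at time one on manifolds with Ricci curvature bounded below. Let $p_t^x$ be the heat kernel, let $\mu$ be an invariant measure, and put $V(r):=\sup_x\mu(B(x,r))$. With constants depending only on $\alpha$, we will show
\begin{align}
\text{curvature}\ge-K\ &\Longrightarrow\ \inf_z\int d(z,y)^2\,dp_t^x(y)\le Ht&&(Kt\le1)\label{IA}\\
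&\Longrightarrow\ V(R)\le C\Big(\frac Rr\Big)^Ne^{CKR^2}\,V(r)&&(1\le r\le R).\label{IB}
\end{align}
These are Theorems \ref{thm:conc} and \ref{thm:BG}. For $K=0$, we also prove
\begin{equation}
\dim\{h:\ \Delta h=0,\ |h|\le C_h(1+d(o,\cdot))^k\}\le C(\alpha,k),\label{IC}
\end{equation}
see Theorem \ref{thm:harm}. This is the analogue of Yau's conjecture, proved for manifolds by Colding and Minicozzi \cite{CM}.

Inequality \eqref{IA} is a coarse counterpart of Bamler's variance bound for Ricci flows \cite{Bam}, whose smooth proof has no meaning here. Our proof rests on one observation. The position of the walk at time $\delta t$ has little influence on its law at time $t$. So this position can be replaced by a deterministic point, and repeating the replacement turns $p_t^x$ into a Dirac mass at total transport cost $O(\sqrt t)$.

We point out what is not proved. In our generality, the infimum in \eqref{IA} and the supremum in the definition of $V$ cannot be omitted (Example \ref{ex:drift}). For unweighted graphs, \eqref{IB} gives doubling for the maximal size of balls, with no restriction on triangles. The conjecture that such graphs are doubling at every single vertex (see \cite{BCH1,BC}) is not settled here. We also do not optimize $N$, and for graphs and $r=1$ the exponents in \cite{BCH1,DLZ} are better.

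\section{Basics}

Throughout, $(X,d)$ is a complete separable metric space, $B(x,r)$ is the closed ball, and all sets and functions are Borel. For probability measures, we write $\|\nu-\nu'\|:=\sup_A|\nu(A)-\nu'(A)|$ and
\[
W(\nu,\nu'):=\sup_{\Lip f\le1}\int f\,d(\nu-\nu').
\]
If $\nu,\nu'$ have finite first moments, Kantorovich duality provides a measure $\pi$ on $X\times X$ with marginals $(\nu-\nu')^+$ and $(\nu-\nu')^-$ such that
\[
\pi(X\times X)=\|\nu-\nu'\|,\qquad \int d(a,b)\,d\pi(a,b)=W(\nu,\nu').
\]
We call $\pi$ a \emph{reduced plan}. Adding the common part $\nu\wedge\nu'$ on the diagonal gives an optimal coupling of $\nu$ and $\nu'$.

\begin{defn}[Laplacian and heat kernel]
A \emph{random walk} is a Markov kernel $(m_x)_{x\in X}$. For scalar or vector valued $f$, we set
\[
\Delta f(x):=\int(f(y)-f(x))\,dm_x(y),\qquad 2\Gamma(f)(x):=\int|f(y)-f(x)|^2\,dm_x(y).
\]
The heat semigroup is $P_t:=e^{t\Delta}=e^{-t}\sum_n t^n(I+\Delta)^n/n!$. The \emph{heat kernel} $p_t^x$ is the probability measure with $P_tf(x)=\int f\,dp_t^x$.
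\end{defn}

\begin{defn}[Regularity]\label{def:reg}
Let $0<\alpha\le1/2$. The walk is \emph{$\alpha$-regular} if for all $x,y\in X$,
\begin{enumerate}[(R1)]
\item $\int e^{d(x,z)}\,dm_x(z)\le1/\alpha$,
\item $\|m_x-m_y\|\le1-\alpha$ if $d(x,y)\le1$,
\item $m_y\big(B(x,d(x,y)-\alpha)\big)\ge\alpha$ if $d(x,y)>1$.
\end{enumerate}
\end{defn}

From now on, the walk is $\alpha$-regular and has coarse Ricci curvature at least $-K$, where $K\ge0$. A time $t>0$ is \emph{admissible} if $Kt\le1$. The letters $c,C$ denote positive constants which depend only on $\alpha$, unless stated otherwise.

The next lemma is standard (cf.\ \cite{O1}).

\begin{lemma}[Basic properties of the semigroup]\label{lem:basic}
Let $x\in X$ and let $t$ be admissible.
\begin{enumerate}[(1)]
\item One has $\Lip P_tf\le e^{Kt}\Lip f$, hence $W(\nu P_t,\nu'P_t)\le e^{Kt}W(\nu,\nu')$. Moreover, $W(p_t^x,\delta_x)\le t/\alpha$.
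\item For bounded $F:X\to\mathbb R^n$,
\[
P_t|F|^2-|P_tF|^2=2\int_0^tP_{t-s}\Gamma(P_sF)\,ds.
\]
\item Let $\Lip f\le1$ and $\bar f:=f-P_tf(x)$. Then $\int\bar f^2\,dp_t^x\le Ct$, and $\int e^{\lambda\bar f}dp_t^x\le e^{C\lambda^2t}$ for $|\lambda|\le1/6$. If $t\ge1$, then $\int|\bar f|^q\,dp_t^x\le C(\alpha,q)\,t^{q/2}$ for all $q\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $I+\Delta$ increases Lipschitz constants by a factor of at most $1+K$, and one step has mean length at most $1/\alpha$. Summing the series for $P_t$ gives (1). For (2), differentiate $s\mapsto P_{t-s}|P_sF|^2$.

In (3), we may assume that $f$ is bounded, by truncation and Fatou's lemma. Each $g_s:=P_{t-s}f$ is $3$-Lipschitz, so the variance bound follows from (2) and (R1). Let $\phi(s):=P_se^{\lambda g_s}(x)$ and $w(y,z):=\lambda(g_s(z)-g_s(y))$. Then
\[
\phi'(s)=\int e^{\lambda g_s(y)}\int(e^{w}-1-w)\,dm_y(z)\,dp_s^x(y)\le C\lambda^2\phi(s),
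\]
because $e^w-1-w\le w^2e^{|w|}\le C\lambda^2e^{d(y,z)}$. This gives the exponential bound. The choice $\lambda=\pm1/(6\sqrt t)$ gives the moments.
\end{proof}

\section{Harnack inequality and gradient estimate}

\subsection{A proof via the maximum principle}

Harnack inequalities can be proved by pushing one of two coupled walkers towards the other and changing the measure \cite{ATW}. On graphs, this was carried out in \cite{Z} and \cite{BCH2}. We implement the same idea by a maximum principle, using the chain rule for the square root from \cite{BHL}. It states that a positive solution of $\partial_tu=\Delta u$ satisfies
\begin{equation}
\partial_t\sqrt u=\Delta\sqrt u+\frac{\Gamma(\sqrt u)}{\sqrt u}.\label{sqrt}
\end{equation}
Indeed, $\Delta u=2\sqrt u\,\Delta\sqrt u+2\Gamma(\sqrt u)$.

\begin{theorem}[Harnack inequality]\label{thm:harnack}
Let $0\le f\le1$, let $\eps>0$ and let $t$ be admissible. Then for all $x,y\in X$,
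\[
P_tf(x)\le\exp\Big(\frac{\eps^2t}{2\alpha}\Big)\sqrt{P_tf(y)}+\frac{2(d(x,y)+\eps)}{\alpha\eps t}.
\]
\end{theorem}

\begin{proof}
By approximation, we may assume $\inf f>0$. Put $\gamma:=\eps^2/(2\alpha)$ and $\beta:=\alpha\eps/2$. Let $\omega(0):=0$ and $\omega(r):=r+\eps$ for $r>0$. With $u:=P_tf$ and $v:=e^{\gamma t}\sqrt u$, we define
\[
\Psi(x,y,t):=u(x,t)-v(y,t)-\frac{\omega(d(x,y))}{\beta t},\qquad M(t):=\sup_{x,y}\Psi(x,y,t)^+ .
\]
We have to show $M=0$. Note that $M$ is lower semicontinuous and $M\le1$. Also, $\Psi\le0$ if $x=y$ or $t\le2/\alpha$.

Fix $x,y$ and an admissible $t$ with $\Psi:=\Psi(x,y,t)>0$. Then $R:=d(x,y)>0$ and $\omega(R)<\beta t$. By \eqref{sqrt},
\[
\partial_t\Psi=\Delta u(x)-\Delta v(y)-E+\frac{\omega(R)}{\beta t^2},\qquad E:=\gamma v(y)+\frac{\Gamma(v)(y)}{v(y)}\ge0 .
\]
Let $\pi$ be an optimal coupling of $m_x$ and $m_y$ which keeps the common part on the diagonal. Then
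\begin{align*}
\Delta u(x)-\Delta v(y)&=\int\Big[\Psi(a,b,t)-\Psi+\frac{\omega(d(a,b))-\omega(R)}{\beta t}\Big]d\pi(a,b)\\
&\le M-\Psi+\frac{KR-\alpha\eps\,\mathbf 1_{R\le1}}{\beta t},
\end{align*}
where we used the curvature bound and (R2).

If $R>1$, the term $E$ provides the same gain. For $z\in B(x,R-\alpha)$, the inequality $\Psi(x,z,t)\le M$ implies
\[
v(z)-v(y)\ge\xi:=\frac\alpha{\beta t}-(M-\Psi).
\]
By (R3), we get $\Gamma(v)(y)\ge\frac\alpha2(\xi^+)^2$, and so $E\ge2\sqrt{\gamma\,\Gamma(v)(y)}\ge\eps\xi$.

In both cases, we conclude
\[
\partial_t\Psi\le(1+\eps)(M-\Psi)+\frac{KR-\alpha\eps}{\beta t}+\frac{\omega(R)}{\beta t^2}
\le(1+\eps)M+K-\frac2t+\frac1t\le(1+\eps)M .
\]
Integrating from the last time at which $\Psi(x,y,\cdot)$ was non-positive, we obtain $M(t)\le(1+\eps)\int_0^tM(s)\,ds$. Gronwall's lemma yields $M=0$.
\end{proof}

We fix $t_0:=16/\alpha$.

\begin{corollary}[Transfer of mass]\label{cor:mass}
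Let $t\ge t_0$ be admissible, let $R>0$ and let $d(x,y)\le R$. Then
\[
p_t^x(A)\ge\tfrac12\ \Longrightarrow\ p_t^y(A)\ge\tfrac1{16}\exp\big(-256R^2/(\alpha^3t)\big).
\]
In particular, there is $c_0=c_0(\alpha)\in(0,1/2)$ with $\|p_t^x-p_t^y\|\le1-c_0$ whenever $d(x,y)\le\sqrt t$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:harnack} with $f=\mathbf 1_A$ and $\eps=16R/(\alpha t)$. The additive term is then at most $1/4$.
\end{proof}

\subsection{The gradient estimate}

On graphs, the next estimate is due to M\"unch \cite{M3}, see also \cite{MS}. The proofs there use steps which lie exactly on a geodesic, and in a continuous space such steps may have probability zero. We iterate Corollary \ref{cor:mass} instead.

\begin{theorem}[Gradient estimate]\label{thm:TV}
For all $x,y\in X$ and all admissible $t$,
\[
\|p_t^x-p_t^y\|\le C\,\frac{1+d(x,y)}{\sqrt t}.
\]
\end{theorem}

\begin{proof}
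The function $\theta(s):=\|p_s^x-p_s^y\|$ is non-increasing. Put $w:=3\sqrt{t_0}\,(1+d(x,y))$, so that $W(p_s^x,p_s^y)\le w$ for admissible $s$. Define
\[
q_j:=(1-c_0/2)^j,\qquad\tau_j:=(2w/q_j)^2\ge t_0,\qquad s_j:=\tau_0+\dots+\tau_{j-1}.
\]
We claim that $\theta(s_j)\le q_j$ as long as $Ks_j\le1$. This is clear for $j=0$.

Assume the claim for $j$, let $Ks_{j+1}\le1$, and let $\pi$ be a reduced plan for $p_{s_j}^x$ and $p_{s_j}^y$. Its mass is at most $q_j$. The pairs at distance greater than $\sqrt{\tau_j}$ have mass at most $w/\sqrt{\tau_j}=q_j/2$. Hence, for every set $A$,
\[
p_{s_{j+1}}^x(A)-p_{s_{j+1}}^y(A)=\int\big(p_{\tau_j}^a(A)-p_{\tau_j}^b(A)\big)d\pi(a,b)\le(1-c_0)q_j+c_0\frac{q_j}2=q_{j+1}.
\]
This proves the claim.

Now choose $j$ with $s_j\le t<s_{j+1}$. Since $s_{j+1}\le Cw^2/q_j^2$, we obtain $\theta(t)\le q_j\le Cw/\sqrt t$.
\end{proof}

\section{Concentration of the heat kernel}

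Lemma \ref{lem:basic}(3) controls one Lipschitz function at a time. This does not locate the heat kernel: on a large expander, every Lipschitz function is concentrated, but no small ball carries much mass. In this section, we show that the heat kernel itself is concentrated.

\subsection{Preliminaries}

The following lemma is the key step. It applies the variance formula to the square root of the heat kernel, viewed as a vector valued function of the starting point. Related comparisons of heat kernels, based on entropy and stationarity, appear in \cite{BDKY}.

\begin{lemma}[Loss of memory]\label{lem:memory}
Let $x\in X$, and let $u,T>0$ be such that $T+u$ is admissible. Then there is $y\in X$ with
\[
\|p_{T+u}^x-p_T^y\|\le C(u/T)^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $A_1,\dots,A_n$ be a partition of $X$, and define $F:X\to\mathbb R^n$ by
\[
F(y):=\Big(\sqrt{p_T^y(A_1)},\dots,\sqrt{p_T^y(A_n)}\Big).
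\]
No constant below depends on the partition. Since $(\sqrt r-\sqrt{r'})^2\le|r-r'|$, Theorem \ref{thm:TV} gives
\begin{equation}
|F(a)-F(b)|^2\le2\|p_T^a-p_T^b\|\le C\,\frac{1+d(a,b)}{\sqrt T}.\label{holder}
\end{equation}

The semigroup improves this H\"older bound to a Lipschitz bound. Let $0<s\le u$, and let $\pi$ be a reduced plan for $p_s^y$ and $p_s^z$. By the Cauchy--Schwarz inequality, \eqref{holder}, Lemma \ref{lem:basic}(1) and Theorem \ref{thm:TV},
\begin{align*}
|P_sF(y)-P_sF(z)|^2&=\Big|\int(F(a)-F(b))\,d\pi(a,b)\Big|^2\\
&\le\|p_s^y-p_s^z\|\cdot\frac C{\sqrt T}\big(1+W(p_s^y,p_s^z)\big)\le C\,\frac{(1+d(y,z))^2}{\sqrt{sT}}.
\end{align*}
By (R1), it follows that $\Gamma(P_sF)\le C/\sqrt{sT}$. This is integrable at $s=0$, and Lemma \ref{lem:basic}(2) yields
\[
\iint|F(y)-F(y')|^2\,dp_u^x(y)\,dp_u^x(y')=4\int_0^uP_{u-s}\Gamma(P_sF)(x)\,ds\le C\sqrt{u/T}.
\]

As $|F|=1$, the Cauchy--Schwarz inequality shows
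\[
\frac12\sum_i|p_T^y(A_i)-p_T^{y'}(A_i)|\le|F(y)-F(y')|.
\]
Along a refining sequence of finite partitions that generates the Borel sets, the left hand side increases to $\|p_T^y-p_T^{y'}\|$. Thus,
\[
\iint\|p_T^y-p_T^{y'}\|\,dp_u^x(y)\,dp_u^x(y')\le C(u/T)^{1/4}.
\]
Choose $y$ for which the integral over $y'$ obeys the same bound. The claim follows from $p_{T+u}^x=\int p_T^{y'}\,dp_u^x(y')$.
\end{proof}

\subsection{Main theorem}

\begin{theorem}[Concentration of the heat kernel]\label{thm:conc}
There is $H=H(\alpha)\ge1$ with the following property. For every $x\in X$ and every admissible $t$, there is $z\in X$ with
\begin{equation}
\int d(z,y)^2\,dp_t^x(y)\le Ht.\label{center}
\end{equation}
Every such $z$ satisfies, for all $r>0$,
\[
p_t^x\big(X\setminus B(z,\sqrt{Ht}+r)\big)\le\exp\big(-c\min\{r^2/t,\,r\}\big).
\]
\end{theorem}

Following \cite{Bam}, we call a point $z$ with \eqref{center} a \emph{center} of $p_t^x$.

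\begin{proof}
By Lemma \ref{lem:memory}, there is $\delta=\delta(\alpha)\in(0,1)$ such that for every $x$ and every admissible $t$, some point $y$ satisfies
\[
\|p_t^x-p_{(1-\delta)t}^y\|\le\tfrac12 .
\]
The common part $\sigma$ of these two measures has mass at least $1/2$. Let $\Lip f\le1$, and let $e_1,e_2$ be the means of $f$ under the two measures. By Lemma \ref{lem:basic}(3),
\[
\frac{|e_1-e_2|}{\sqrt2}\le\|f-e_1\|_{L^2(\sigma)}+\|f-e_2\|_{L^2(\sigma)}\le C\sqrt t.
\]
Taking the supremum over $f$ gives
\[
W\big(p_t^x,p_{(1-\delta)t}^y\big)\le C\sqrt t.
\]

We iterate this with $T_j:=(1-\delta)^jt$. We obtain points $x_0=x,x_1,x_2,\dots$ with $W(p_{T_j}^{x_j},p_{T_{j+1}}^{x_{j+1}})\le C\sqrt{T_j}$. By Lemma \ref{lem:basic}(1),
\[
W(p_t^x,\delta_{x_n})\le C\sum_{j<n}\sqrt{T_j}+\frac{T_n}\alpha\le C\sqrt t+\frac{T_n}\alpha .
\]
For large $n$, the point $z:=x_n$ therefore satisfies $\int d(z,\cdot)\,dp_t^x\le C\sqrt t$. The variance bound in Lemma \ref{lem:basic}(3) for $f=d(z,\cdot)$ gives \eqref{center}. The tail estimate follows from the exponential bound in the same lemma and Markov's inequality.
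\end{proof}

Under positive curvature $\kappa$, the walk has a unique invariant probability measure with finite first moment, and the standard bound for its mean distance is of order $1/\kappa$ \cite{O1}. We obtain the Riemannian order $1/\sqrt\kappa$.

\begin{corollary}[Bonnet--Myers estimate in the mean]
Suppose that $W(m_x,m_y)\le(1-\kappa)d(x,y)$ for some $\kappa>0$ and all $x,y$. Then this invariant measure $\nu$ satisfies $\iint d(x,y)\,d\nu(x)\,d\nu(y)\le C/\sqrt\kappa$.
\end{corollary}

\begin{proof}
As in Lemma \ref{lem:basic}(1), we have $W(p_t^x,p_t^y)\le e^{-\kappa t}d(x,y)$. So centers of $p_t^x$ and $p_t^y$ are at distance at most $2\sqrt{Ht}+e^{-\kappa t}d(x,y)$. Hence,
\[
\iint d(a,b)\,dp_t^x(a)\,dp_t^y(b)\le4\sqrt{Ht}+e^{-\kappa t}d(x,y).
\]
Integrate with respect to $\nu\otimes\nu$ and take $t=1/\kappa$.
\end{proof}

\section{The Bishop--Gromov inequality}

\begin{defn}[Maximal volume]
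A measure $\mu$ on $X$ is \emph{subinvariant} if $\int m_x(A)\,d\mu(x)\le\mu(A)$ for all $A$. Its \emph{maximal volume function} is $V(r):=\sup_x\mu(B(x,r))$.
\end{defn}

Invariant measures, in particular reversible ones, are subinvariant. Subinvariance passes from $m_x$ to $p_t^x$ by the series for $P_t$.

\subsection{Main theorem}

Zhou \cite{Z} observed on graphs that a Harnack inequality turns diffusive displacement into doubling. We run this argument around the center of the heat kernel.

\begin{theorem}[Bishop--Gromov inequality]\label{thm:BG}
There are constants $C$ and $N$, depending only on $\alpha$, such that for every subinvariant measure and all $1\le r\le R$,
\[
V(R)\le C\Big(\frac Rr\Big)^Ne^{CKR^2}\,V(r).
\]
\end{theorem}

\begin{proof}
Let $\rho:=\max\{1,K^{-1/2}\}\in[1,\infty]$. We first show
\begin{equation}
V(R)\le e^{CR^2/r^2}\,V(r)\qquad\text{for }1\le r\le\rho\text{ and }R\ge r.\label{gauss}
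\end{equation}

Let $r\ge1$. If $r<d(x,y)\le r+\alpha$, then $m_y(B(x,r))\ge\alpha$ by (R3). Subinvariance gives
\begin{equation}
\mu(B(x,r+\alpha))\le(1+1/\alpha)\,\mu(B(x,r)).\label{onestep}
\end{equation}
Thus $V(R)\le e^{CR}V(r)$. This proves \eqref{gauss} for $r\le r_0:=\sqrt{2Ht_0}$.

Now let $r_0<r\le\rho$. Then $t:=r^2/(2H)\ge t_0$ is admissible. Fix $x\in X$ and a center $z$ of $p_t^x$. By \eqref{center}, we have $p_t^x(B(z,r))\ge1/2$. Corollary \ref{cor:mass} yields
\[
\mu(B(z,r))\ge\int_{B(x,R)}p_t^y(B(z,r))\,d\mu(y)\ge e^{-CR^2/r^2}\,\mu(B(x,R)).
\]
Taking the supremum over $x$ proves \eqref{gauss}.

In particular, $V(2r)\le CV(r)$ for $1\le r\le\rho$. Iteration gives $V(R)\le C(R/r)^NV(r)$ for $1\le r\le R\le\rho$. If $R>\rho$, then \eqref{gauss} gives $V(R)\le e^{CKR^2}V(\rho)$. Moreover, $V(\rho)\le C(R/r)^NV(r)$, by the previous case if $r\le\rho$ and by monotonicity otherwise. This finishes the proof.
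\end{proof}

\subsection{Consequences}

In this subsection, $\mu$ is subinvariant and $0<V(1)<\infty$. By \eqref{onestep}, every ball of radius at least $1$ has positive finite measure.

For reversible walks, the volume of a ball controls how far the center can drift. In particular, the walk is diffusive from every starting point if balls of equal radius have comparable measure.

\begin{corollary}[Displacement]
Let $K=0$, and let the walk be reversible with respect to $\mu$. Then for $x\in X$ and $t\ge t_0$,
\[
\int d(x,y)\,dp_{2t}^x(y)\le C\sqrt{Qt},\qquad Q:=\frac{V(\sqrt t)}{\mu(B(x,\sqrt t))}.
\]
\end{corollary}

\begin{proof}
Let $z$ be a center of $p_t^x$, and put $A:=B(z,2\sqrt{Ht})$ and $B:=B(x,\sqrt t)$. By reversibility and Corollary \ref{cor:mass},
\[
\int_Ap_t^w(B)\,d\mu(w)=\int_Bp_t^y(A)\,d\mu(y)\ge c\,\mu(B).
\]
Theorem \ref{thm:BG} gives $\mu(A)\le CV(\sqrt t)$, so some $w\in A$ has $p_t^w(B)\ge c/Q$. Let $f:=d(x,\cdot)$. Chebyshev's inequality and Lemma \ref{lem:basic}(3) give $P_tf(w)\le C\sqrt{Qt}$. As $P_tf$ is $1$-Lipschitz,
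\[
P_{2t}f(x)\le P_tf(w)+\int d(w,\cdot)\,dp_t^x\le C\sqrt{Qt}+3\sqrt{Ht}.\qedhere
\]
\end{proof}

Next, we extend Milnor's theorem \cite{Mil}, and the almost nilpotency theorem for almost non-negative Ricci curvature, to coarse curvature. We use the following result of Breuillard, Green and Tao \cite[Corollary 11.2]{BGT}. For every $L$ there is $j(L)$ such that a group with a finite symmetric generating set $S\ni1$ is virtually nilpotent if it contains a finite set $A\supseteq S^{j(L)}$ with $|A^2|\le L|A|$.

\begin{corollary}[Groups of isometries]
Let a group $G$ act on $X$ by $\mu$-preserving isometries. Fix $o\in X$, and suppose that $S_r:=\{g\in G:d(o,go)\le r\}$ is finite for every $r$.
\begin{enumerate}[(1)]
\item If $K=0$, then every finitely generated subgroup of $G$ is virtually nilpotent.
\item There is $\eps(\alpha)>0$ such that $G$ is virtually nilpotent if every point of $X$ is within distance $D\ge1$ of $Go$ and $KD^2\le\eps(\alpha)$.
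\end{enumerate}
\end{corollary}

\begin{proof}
(1) The balls $B(go,1)$ with $g\in S_R$ cover each point at most $|S_2|$ times. Hence $|S_R|\le|S_2|\,V(R+1)/\mu(B(o,1))$, which is polynomially bounded in $R$. Gromov's theorem on groups of polynomial growth \cite{Gro} applies.

(2) Let $\ell:=1+2\log(1/\alpha)$. By (R1), a step is longer than $\ell$ with probability less than $\alpha$. By (R3), any two points are therefore joined by a finite chain with steps at most $\ell$. So $S:=S_{2D+\ell}$ generates $G$.

Let $r\ge4D$ and $Kr^2\le1$. Then $\mu(B(go,r/2))\ge V(r/4)$ for all $g$. Take a maximal subset of $S_{2r}$ whose orbit points are at mutual distance greater than $r$. By Theorem \ref{thm:BG}, it has at most $V(3r)/V(r/4)\le L(\alpha)$ elements. Thus $S_r^2\subseteq S_{2r}$ is covered by $L$ left translates of $S_r$.

For $r:=\max\{4,j(L)\}(2+\ell)D$, we also have $S^{j(L)}\subseteq S_r$. The result of \cite{BGT} applies as soon as $Kr^2\le1$.
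\end{proof}

\section{Harmonic functions}

In this section, $K=0$. Fix $o\in X$ and $k\ge0$. Let $\mathcal H_k$ be the space of functions $h$ with $\Delta h=0$ and $|h|\le C_h(1+d(o,\cdot))^k$. By (R1), the series for $P_th$ converges absolutely, and so $P_th=h$.

As in \cite{CM}, we play compactness at one scale against polynomial growth over many scales. The proof for graphs in \cite{BCH2} uses volume bounds and reversibility. We use no reference measure and work on balls around the moving center of the heat kernel.

\subsection{Preliminaries}

\begin{lemma}[Domination]\label{lem:dom}
For $M\ge1$ and $\eta>0$, there are $L,t_1\ge1$, depending only on $\alpha,M,\eta$, with the following property. If $t\ge t_1$, $d(x,y)\le M\sqrt t$ and $0\le f\le1$, then
\[
P_tf(x)\le L\,P_tf(y)+\eta.
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:harnack} with $\eps=\lambda/\sqrt t$. The additive term is at most $2M/(\alpha\lambda)+2/(\alpha t)$, which is below $\eta/2$ for large $\lambda$ and $t$. Then use $e^{\lambda^2/(2\alpha)}\sqrt s\le Ls+\eta/2$ for a suitable $L$.
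\end{proof}

\begin{lemma}[Uniform compactness]\label{lem:compact}
For $\eta>0$, there are $\mathcal N$ and $t_1$, depending only on $\alpha,\eta$, with the following property. For $t\ge t_1$ and $z\in X$, the set $\{f:|f|\le1\}$ splits into at most $\mathcal N$ classes such that any $f,g$ in one class satisfy
\[
|P_{2t}f-P_{2t}g|\le\eta\quad\text{on }B(z,2\sqrt t).
\]
\end{lemma}

\begin{proof}
Let $L_0$ be given by Lemma \ref{lem:dom} for the parameters $(2,\eta/4)$, and put $\eta_1:=\eta/(16L_0)$. Let $z'$ be a center of $\lambda:=p_t^z$, and let $\nu:=p_t^{z'}$. With $M:=1+\sqrt{H/\eta_1}$ and $B:=B(z',M\sqrt t)$, Theorem \ref{thm:conc} gives $\lambda(X\setminus B)\le\eta_1$.

Let $L$ be given by Lemma \ref{lem:dom} for $(M,\eta_1)$. For $x\in B$, the measure $(p_t^x-L\nu)^+$ has mass at most $\eta_1$. The remaining part $p_t^x\wedge L\nu$ has a density $\varphi(x,\cdot)\le L$ with respect to $\nu$, which can be chosen jointly measurable. The operator
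\[
\mathcal T:L^2(\nu)\to L^2(\lambda),\qquad\mathcal Tf(x):=\mathbf 1_B(x)\int\varphi(x,y)f(y)\,d\nu(y),
\]
satisfies $\|P_tf-\mathcal Tf\|_{L^1(\lambda)}\le2\eta_1$ for $|f|\le1$.

Its Hilbert--Schmidt norm is at most $L$, so its $j$-th singular value is at most $L/\sqrt j$. The image of the unit ball thus splits into at most $\mathcal N(L,\eta_1)$ sets of diameter at most $4\eta_1$ in $L^2(\lambda)$. This defines the classes.

If $f,g$ lie in one class, then $\|P_tf-P_tg\|_{L^1(\lambda)}\le8\eta_1$. We apply Lemma \ref{lem:dom} to $|P_tf-P_tg|/2$ and obtain, on $B(z,2\sqrt t)$,
\[
|P_{2t}f-P_{2t}g|\le P_t|P_tf-P_tg|\le8L_0\eta_1+\eta/2=\eta.\qedhere
\]
\end{proof}

\subsection{Main theorem}

\begin{theorem}[Finite dimensionality]\label{thm:harm}
If $K=0$, then $\dim\mathcal H_k\le C(\alpha,k)$.
\end{theorem}

\begin{proof}
Let $q:=2k+2$. For $t\ge1$, choose a center $z_t$ of $p_t^o$ and define a norm on $\mathcal H_k$ by
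\[
\|h\|_t:=\sup_X\frac{|h|}{w_t},\qquad w_t:=\Big(1+\frac{d(z_t,\cdot)}{\sqrt t}\Big)^q.
\]
Let $\Lambda\ge2$, $T:=\Lambda t$ and $s:=T-t$. By Lemma \ref{lem:basic}(1) and Theorem \ref{thm:conc},
\[
W(p_s^y,\delta_{z_T})\le W(p_s^y,p_s^{z_t})+W(\delta_{z_t}P_s,p_t^oP_s)+W(p_T^o,\delta_{z_T})\le d(y,z_t)+2\sqrt{HT}.
\]
The moment bound in Lemma \ref{lem:basic}(3) for $d(z_T,\cdot)$ then gives
\begin{equation}
\big(P_s(w_T^2)(y)\big)^{1/2}\le C_1\Big(1+\frac{d(y,z_t)}{\sqrt T}\Big)^q,\label{weight}
\end{equation}
where $C_1=C_1(\alpha,k)$ does not depend on $\Lambda$. Since $q/2=k+1$, we can fix $\Lambda=\Lambda(\alpha,k)$ so large that
\[
2^{q+1}C_1\Lambda^{-q/2}\le\eta:=\tfrac12\Lambda^{-k}.
\]

We claim that there are $\mathcal N$ and $t_2\ge1$, depending only on $\alpha,k$, such that for $t\ge t_2$ the unit ball of $\|\cdot\|_T$ splits into at most $\mathcal N$ sets of $\|\cdot\|_t$-diameter at most $\eta$.

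Let $\|h\|_T\le1$. Outside $B(z_t,\sqrt T)$, the identity $h=P_sh$ and \eqref{weight} give
\[
|h|/w_t\le2^qC_1\Lambda^{-q/2}\le\eta/2.
\]
To treat the ball itself, put $J:=4^{q+1}C_1^2/\eta$ and $h^J:=\max\{-J,\min\{h,J\}\}$. On $B(z_t,\sqrt T)$, inequality \eqref{weight} gives
\[
|h-P_sh^J|\le P_s(w_T^2)/J\le\eta/4.
\]
We apply Lemma \ref{lem:compact} to the functions $h^J/J$, with accuracy $\eta/(2J)$ and time $s/2$. Since $\sqrt T\le2\sqrt{s/2}$, any $h,g$ from one class satisfy $|h-g|\le\eta$ on $B(z_t,\sqrt T)$. As $w_t\ge1$, the claim follows.

Now let $E\subseteq\mathcal H_k$ be a subspace of finite dimension $n\ge1$, equipped with a Lebesgue measure $\vol$. Let $U_t\subset E$ be the unit ball of $\|\cdot\|_t$. The claim implies
\[
\vol U_{\Lambda^jt_2}\le(\mathcal N\eta^n)^j\vol U_{t_2}\qquad(j\ge1).
\]
On the other hand, $d(o,z_t)\le t/\alpha+\sqrt{Ht}\le Ct$, so $\|h\|_t=O(t^k)$ for each $h\in E$. Applying this to a basis gives $\vol U_{\Lambda^jt_2}\ge c_E\Lambda^{-jkn}$ with $c_E>0$ independent of $j$.

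Letting $j\to\infty$ yields $\Lambda^{-kn}\le\mathcal N\eta^n$. This means $2^n\le\mathcal N$.
\end{proof}

\section{Examples}

\subsection{Regular random walks}

\begin{example}[Graphs]
Consider a connected graph with edge lengths in $[2,L]$ and the induced path metric. Suppose that $m_x$ is supported on $x$ and its neighbors, and gives mass at least $q>0$ to each neighbor. Then (R2) is trivial, and the first edge of a shortest path gives (R3). So the walk is $\alpha$-regular with $\alpha=\min\{q,e^{-L}\}$. Any edge lengths of bounded ratio can be rescaled to this range.
\end{example}

Non-negative Lin--Lu--Yau curvature means $K=0$ for the half-lazy simple random walk, and the vertex degree is an invariant measure for this walk. Theorems \ref{thm:conc} and \ref{thm:BG} therefore contain the following statement.

\begin{corollary}[Unweighted graphs]
Let a connected graph have degrees at most $D$ and non-negative Lin--Lu--Yau curvature. Then for all $r>0$,
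\[
\sup_x\#B(x,2r)\le C(D)\sup_x\#B(x,r).
\]
Moreover, two independent continuous-time simple random walks started at the same vertex satisfy $\mathbb E\,d(X_t,X_t')^2\le C(D)\,t$ for all $t>0$.
\end{corollary}

\begin{example}[Length spaces]\label{ex:length}
Let $X$ be a length space with a measure $\nu$, and let $A\ge2$. Suppose that for all $x$,
\[
0<\nu(B(x,3))\le A\,\nu(B(x,\tfrac14))<\infty,\qquad m_x\ge\frac{\nu|_{B(x,2)}}{A\,\nu(B(x,2))},\qquad\int e^{d(x,\cdot)}dm_x\le A.
\]
Then the walk is $A^{-2}$-regular. Indeed, if $d(x,y)\le1$, then $m_x$ and $m_y$ share mass at least $A^{-2}$ on $B(x,1)$. If $d(x,y)>1$, choose $w$ with $d(y,w)\le1$ and $d(w,x)\le d(x,y)-3/4$. Then $m_y(B(w,1/4))\ge A^{-2}$, which gives (R3).

This includes Ollivier's basic example, the walk that jumps to a $\nu$-uniform point of $B(x,2)$, whenever the first condition holds. By the heat kernel bounds of \cite{LY}, it also includes Brownian motion at time one on a complete $n$-manifold with $\mathrm{Ric}\ge-1$, with $A=A(n)$. Hence such a manifold has polynomial volume growth if its heat semigroup does not increase Lipschitz constants at the single time $t=1$.
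\end{example}

\subsection{Limits of the statements}

\begin{example}[Centers and suprema are needed]\label{ex:drift}
On the path $\{0,1,2,\dots\}$, let the walk step right with probability $1/4$, step left with probability $1/2$ when possible, and stay otherwise. The measures $m_x$ are stochastically increasing in $x$ and the drift is non-increasing, so $K=0$. The measure $\mu(x)=2^{-x}$ is reversible.

For $x\ge2r$, the ratio $\mu(B(x,2r))/\mu(B(x,r))$ is of order $2^r$. For $x\gg t\gg1$, the centers of $p_t^x$ are at distance about $t/4$ from $x$. So neither \eqref{IA} with $z=x$ nor the pointwise version of \eqref{IB} holds.
\end{example}

\begin{example}[Covering numbers can be superpolynomial]\label{ex:surface}
Let $k(r):=(1+r^2)^{-3/4}$, and let $\phi$ solve $\phi''=k\phi$ with $\phi(0)=0$ and $\phi'(0)=1$. The plane with the metric $dr^2+\phi(r)^2d\theta^2$ has Gauss curvature $-k\in[-1,0)$, so it has bounded geometry. Since $r^2k(r)\to\infty$, Sturm comparison shows that $\phi$ grows faster than every power of $r$. The same then holds for the number of unit balls needed to cover a ball of radius $r$.

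Let $f$ be the radial function with $f'(r)=\int_0^rk$. Then $f'$ is bounded, $f''=k$, and
\[
f'\,\phi'/\phi\ge rk\cdot\frac1r=k,
\]
because $k$ is decreasing and $\phi$ is convex. Hence $\mathrm{Ric}+\operatorname{Hess}f\ge0$. By the Bakry--\'Emery gradient estimate, the diffusion with drift $-\nabla f$, observed at time one, has $K=0$. As the geometry and the drift are bounded, it satisfies the conditions of Example \ref{ex:length} with $\nu$ the Riemannian area.

So the polynomial bound for the counting measure in \cite{DLZ} has no analogue for general spaces. Theorem \ref{thm:BG} for the invariant measure $e^{-f}\nu$ and Theorems \ref{thm:conc} and \ref{thm:harm} still apply.
\end{example}

\end{document}
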